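\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defi}{Definition}[section]
\newtheorem{teo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{nota}[defi]{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tJ}{\widetilde{J}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\oE}{\overline{E}}

\title{The Fundamental Group Scheme of a Family of Curves in Mixed Characteristic Determines the Family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} Let $S$ be a connected Dedekind scheme of generic characteristic zero on which some prime is invertible and some prime is not, for instance the spectrum of any discrete valuation ring of mixed characteristic. We prove that a smooth projective $S$-curve of genus at least two with a section is determined by its fundamental group scheme, and even by the three-step solvable quotient of it. If one fiber of characteristic $p$ is non-hyperelliptic and has positive $p$-rank, the metabelian quotient is enough, whereas the abelian one is not. There is no assumption on the residue fields or on the ramification. The main step is a Torelli theorem for the $p$-divisible groups of the abelian \'etale covers of $\ell$-power degree.

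\medskip
\noindent\textbf{Mathematics Subject Classification}: Primary: 14H30, 14L15. Secondary: 14L05, 14F30.\\
\textbf{Key words}: fundamental group scheme, anabelian geometry, $p$-divisible group, Cartier crystal.

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective curve over a Dedekind scheme $S$, with a section $x$. The fundamental group scheme $\pi_1(X,x)$ classifies pointed torsors over $X$ under finite and flat $S$-group schemes (cf.\ \cite{Gas}, \cite{AEG}). Antei proved in \cite{Ant} that its abelianization is $\varprojlim J_X[N]$, where $J_X$ is the Jacobian. This group scheme can be constant along a six-dimensional family of curves (cf.\ section \ref{sez:Ex}). Grothendieck's anabelian conjectures lead one to ask whether the non-commutative torsors recover the curve. We show that they do. Write $\pi_1(X,x)^{(m)}$ for the maximal $m$-step solvable quotient, so that $m=1$ is the case treated in \cite{Ant}.

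\begin{teo}\label{teoMain}
Let $S$ be a connected Dedekind scheme whose function field has characteristic zero. Assume that a prime $\ell$ is invertible on $S$ and that $S$ has a point $s$ of characteristic $p>0$. Let $(X,x)$ and $(X',x')$ be pointed smooth projective $S$-curves of genus at least two.
\begin{enumerate}
\item For every isomorphism of $S$-group schemes
$$\alpha:\pi_1(X,x)^{(3)}\to\pi_1(X',x')^{(3)}$$
there is a unique $S$-isomorphism $f:X\to X'$ inducing the same map as $\alpha$ on the $\ell$-adic Tate modules of the Jacobians.
\item If the geometric fiber of $X$ at $s$ is non-hyperelliptic and has positive $p$-rank, the same holds with $\pi_1^{(2)}$ in place of $\pi_1^{(3)}$.
\end{enumerate}
In particular $\pi_1(X,x)\simeq\pi_1(X',x')$ implies $X\simeq X'$.
\end{teo}

In \textbf{Corollary \ref{corProl}} we add that an isomorphism of the whole fundamental group schemes is geometric on the pro-$\ell$ quotients. We do not claim that $f(x)=x'$. Both results follow from \textbf{Theorem \ref{teoTorelli}}, in which the base is a complete discrete valuation ring with algebraically closed residue field. It says that a curve whose closed fiber is as in (2) is determined by the $p$-divisible groups of its abelian \'etale covers of $\ell$-power degree, with the actions of the covering groups.

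The closest earlier results concern the \'etale fundamental group. After Tamagawa's work \cite{Tam1}, Mochizuki proved that a hyperbolic curve is determined by the Galois action on its pro-$p$ fundamental group when the base field embeds in a finitely generated extension of $\mathbb{Q}_p$ (cf.\ \cite{Mo1}, which also has a five-step solvable version) or of the fraction field of $W(\overline{\mathbb{F}}_p)$ (cf.\ \cite{Mo2}). For solvable versions over finitely generated fields see \cite{Yam} and \cite{Met}. Applied to the prime $\ell$, Mochizuki's theorem gives the last sentence of Theorem \ref{teoMain} when, for example, the function field of $S$ is a number field. When the residue field is finite, the Frobenius element can be used to recover the closed fiber (cf.\ \cite{ST}).

None of this is available over a base such as $W(k)$ with $k$ algebraically closed. There is no Frobenius element, and the Galois group acts trivially on the prime-to-$p$ fundamental group. The pro-$p$ fundamental group of the generic fiber is not a quotient of $\pi_1(X,x)$, because it has Hodge--Tate weights greater than one.

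Our proof runs as follows. For most line bundles $L$ of $\ell$-power order on the closed fiber $C$, the $L$-part of the $p$-divisible group of the corresponding cover is ordinary, so it has a Serre--Tate parameter. The logarithms of these parameters are the values of a single algebraic section $\lambda$ of a difference module $E$ over the Witt vectors of a function field (section \ref{sez:ST}). This section has a pole along Raynaud's theta divisor (\textbf{Proposition \ref{propPole}}), so it is not zero. The module $E/p$ is simple and determines $C$ up to a Frobenius twist (\textbf{Proposition \ref{propMellin}}). Hence $\lambda$ generates $E[1/p]$, and the $p$-divisible groups determine $E$. The pole then removes the twist and a scalar ambiguity, and deformation theory identifies the lifting.

Several ideas are borrowed. Counting torsion points on the theta divisor of \cite{Ray} in order to study fundamental groups is due to Raynaud and Tamagawa (cf.\ \cite{Tam2}). We use Dwork's construction of the unit root subspace (cf.\ \cite{Katz}) and the Frobenius argument of \cite{BO}. Serre--Tate parameters of Jacobians were studied by crystalline methods in \cite{DO}. The analysis of $E/p$ rests on Baudin's form \cite{Bau} of the generic vanishing theory of Hacon and Patakfalvi \cite{HP}, and is analogous to the algebraic Mellin transform of \cite{LS}. For other ways of recovering a curve from the Jacobians of its covers see \cite{BKT}, \cite{BV} and \cite{Vol}.

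\begin{nota}
A curve is smooth and projective, with geometrically connected fibers of genus $g\geq2$. We denote by $k$ an algebraically closed field of characteristic $p\neq\ell$, by $W$ its ring of Witt vectors and by $\sigma$ the Frobenius of a ring of Witt vectors. We denote by $R$ a complete discrete valuation ring of characteristic zero with residue field $k$, maximal ideal $\fm$ and fraction field $K$. For a profinite group $\Pi$ we set $\Pi[N]:=\ker(\Pi\to\Pi^{ab}/N)$. We shall use several times that the automorphisms of a curve act faithfully on the $\ell$-adic Tate module of its Jacobian.
\end{nota}

\section{Preliminaries}

\subsection{Solvable torsors}

Let $(X,x)$ be a pointed curve over $S$ as in Theorem \ref{teoMain}, let $\bar\eta$ be a geometric generic point of $S$, and set $\Pi:=\pi_1^{\textrm{\'et}}(X_{\bar\eta},x)$. A reduction of structure group of a finite torsor over $X_\eta$ extends to $X$ (\cite{AEG}, Proposition 3.1). So $\pi_1(X,x)$ is the limit of the groups of those pointed torsors whose generic fiber is geometrically connected. We define $\pi_1(X,x)^{(m)}$ by keeping only the groups whose generic fiber has derived length at most $m$. The groups of $\bar\eta$-points of all these group schemes are Galois-equivariant quotients of $\Pi$.

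For a pointed curve $(Y,y)$ over $S$ and $N\geq1$ set
$$Y_N:=\{(z,b)\in Y\times_S J_Y:\ Nb=[z-y]\}.$$
It is pointed by $(y,0)$, and it is again a curve if $N$ is invertible on $S$.

\begin{lem}\label{lemTorsor}
Let $(Y,y)$ be a curve which is a pointed torsor over $X$ under a finite \'etale group scheme $G$. Then $Y_N\to X$ is a torsor under a finite and flat extension of $G$ by $J_Y[N]$. If $Y_{\bar\eta}$ corresponds to $U\subset\Pi$, then $(Y_N)_{\bar\eta}$ corresponds to $U[N]$.
\end{lem}
\begin{proof}
Let $G$ act on the left. The pairs $(c,\gamma)\in J_Y\rtimes G$ with $Nc=[\gamma y-y]$ form an extension of $G$ by $J_Y[N]$. It acts on $Y_N$ by $(z,b)\mapsto(\gamma z,\gamma_*b+c)$, and the action is simply transitive on the fibers over $X$. The last assertion is the usual description of the maximal abelian \'etale cover of exponent $N$.
\end{proof}

Consequently $\Pi/\Pi[\ell^n][p^m]$ is a quotient of $\pi_1(X,x)^{(2)}(\bar\eta)$, and the group $\Pi/\Pi[\ell^e][\ell^n][p^m]$ is a quotient of $\pi_1(X,x)^{(3)}(\bar\eta)$. The operation $[N]$ commutes with surjections. Hence these quotients are preserved by any isomorphism of the group schemes in question.

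\subsection{Raynaud's theta divisor}

Let $C$ be a curve over $k$, with canonical sheaf $\omega$, and let $J=\mathbf{Pic}^0_{C/k}$. We rigidify line bundles along a fixed point of $C$. Let $\mathcal{B}=F_*\cO_C/\cO_{C^{(p)}}\subset F_*\omega$ be the sheaf of locally exact differentials. By \cite{Ray}, \S4.1, the set
$$\Theta:=\{L\in J:\ H^0(C^{(p)},\mathcal{B}\otimes L^{(p)})\neq0\}$$
is the support of a symmetric ample divisor. If $L^p\not\simeq\cO_C$, the Frobenius map $F:H^1(L)\to H^1(L^p)$ is bijective exactly when $L\notin\Theta$.

For an abelian variety $Z$ over $k$, let $\tZ$ be the limit of the tower $\cdots\xrightarrow{p}Z\xrightarrow{p}Z$. It is a perfect integral scheme on which multiplication by $p$ is an automorphism. We denote its function field by $\KK_Z$. A point of $Z(k)$ of $\ell$-power order has a unique lifting to $\tZ(k)$ of the same order, and we identify the two.

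\begin{defi}
Let $A$ be a perfect $k$-algebra and $z\in\tJ(A)$. Let $L_z$ be the line bundle on $C_A$ given by the image of $z$ in $J(A)$. We say that $z$ is \emph{good} if this image avoids $\Theta\cup J[p]$. We say that $z$ has \emph{good past} if $p^{-i}z$ is good for all $i\geq1$, and that $z$ is \emph{ordinary} if $p^iz$ is good for all $i\in\ZZ$.
\end{defi}

The generic point is ordinary. When $A$ is local, each of these conditions can be checked at the closed point.

\begin{lem}\label{lemCount}
The proportion of ordinary points in $J[\ell^n](k)$ tends to $1$ as $n\to\infty$.
\end{lem}
\begin{proof}
If $H$ is very ample, $J[\ell^n]$ is cut out by divisors numerically equivalent to $\ell^{2n}H$. Intersecting $\Theta$ with $g-1$ general ones shows that it contains $O(\ell^{n(2g-2)})$ points of $J[\ell^n]$. An orbit of multiplication by $p$ has at most $\ell^n$ elements. So $O(\ell^{n(2g-1)})$ of the $\ell^{2ng}$ points are not ordinary.
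\end{proof}

\begin{lem}\label{lemPast}
If $C$ has positive $p$-rank, there is a point $\zeta$ of the scheme $\tJ$ which has good past and lies over a generic point of $\Theta$.
\end{lem}
\begin{proof}
Taking images under multiplication by $p$ defines a surjective self-map of the set of prime divisors of $J$. The stabilizer of $\Theta$ in $J(k)$ is finite and $J[p^\infty](k)$ is infinite. So there are a component $D$ of $\Theta$ and $c\in J[p^\infty](k)$ with $D+c\neq D$.

Some iterated preimage of $D$ is not periodic. Indeed, if $D$ itself is periodic, choose $m$ with $p^mD=D$ and $p^mc=0$. Then $p^m(D+c)=D$, and $D+c$ is not periodic because the self-map is injective on periodic elements.

Choose prime divisors $D=D_0,D_1,\dots$ with $pD_{i+1}=D_i$, one of which is not periodic. From that term on they are pairwise distinct. So there is a last index $j$ such that $D_j\subset\Theta$. The generic points of $D_j,D_{j+1},\dots$ define $\zeta$. They do not lie in $J[p]$, since $g\geq2$.
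\end{proof}

\subsection{Cartier crystals}

Let $Z$ be an abelian variety over $k$ with dual $\widehat Z$. A Cartier module on $\widehat Z$ is a coherent sheaf $\cM$ with a map $\kappa:F_*\cM\to\cM$, where $F$ is the absolute Frobenius. A $V$-module on $Z$ is a coherent sheaf $\cP$ with a map $\cP\to V^*\cP$, where $V:Z\to Z$ is the absolute Verschiebung, so that $V\circ F=p$. Such an object is nilpotent if an iterate of its structure map is zero. The quotient categories by the nilpotent objects are those of Cartier crystals and of $V$-crystals.

Let $\mathrm{FM}$ denote Grothendieck duality on $\widehat Z$ followed by the Fourier--Mukai transform whose kernel is the Poincar\'e bundle.

\begin{teo}\label{teoBaudin}
The functor $\cM\mapsto\mathcal{H}^0\mathrm{FM}(\cM)$ induces an anti-equivalence between Cartier crystals on $\widehat Z$ and $V$-crystals on $Z$.
\end{teo}
\begin{proof}
See \cite{Bau}, Theorem 3.2.1.
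\end{proof}

\section{The generic Serre--Tate parameter}

\subsection{A difference module which determines the closed fiber}

Let $q:Z\to J$ be a surjective homomorphism of abelian varieties and let $z\in\tJ(\KK_Z)$ be the image of the generic point of $\tZ$. Set
$$\oE_Z:=H^1(L_z)\otimes_{\KK_Z}H^1(L_z^{-1}).$$
This space has dimension $(g-1)^2$ and does not depend on the rigidification. We regard its elements as rational sections on $\tZ$ and define
\begin{equation}\label{eqPhi}
(\Phi e)(w):=(F\otimes F)\big(e(p^{-1}w)\big).
\end{equation}
The map $\Phi$ is bijective. It is semilinear for the automorphism of $\KK_Z$ which sends $h$ to $w\mapsto h(p^{-1}w)^p$.

\begin{prop}\label{propMellin}
Assume that $C$ is not hyperelliptic.
\begin{enumerate}
\item The $\Phi$-module $\oE_Z$ is simple, and its ring of endomorphisms is $\mathbb{F}_p$.
\item Let $C'$ be a curve of genus $g$ with a surjection $q':Z\to J'$, and assume that $\oE_Z\simeq\oE'_Z$ as $\Phi$-modules. Then, after possibly exchanging $C$ and $C'$, there is a finite purely inseparable $k$-morphism $\varphi:C\to C'$ such that $q=\pm\varphi^*\circ q'$.
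\end{enumerate}
\end{prop}

The proof needs two lemmas.

\begin{lem}\label{lemProd}
A dominant rational map $C\times C\dashrightarrow C'\times C'$ between squares of curves has the form $(x,y)\mapsto(h_1x,h_2y)$ or $(x,y)\mapsto(h_1y,h_2x)$.
\end{lem}
\begin{proof}
A rational map $C\times C\dashrightarrow C'\subset J'$ is a morphism of the form $a(x)+b(y)$. If $a$ and $b$ were both non-constant, then $C'=a(C)+b(y)$ for all $y$, and $C'$ would be stable under infinitely many translations.
\end{proof}

Let $\hat q:J\to\widehat Z$ be the dual of $q$, which has finite kernel. Define
$$\delta:C\times C\to\widehat Z,\qquad (x,y)\mapsto\hat q[x-y].$$
Let $T$ be its image, and consider the Cartier module $\cM:=\delta_*\omega_{C\times C}$.

\begin{lem}\label{lemSimple}
If $C$ is not hyperelliptic, then $k(C\times C)$ is finite and purely inseparable over $k(T)$, and $R^i\delta_*\omega_{C\times C}=0$ for $i>0$. The crystal $\cM$ is simple, it is non-zero at the generic point of $T$, and its ring of endomorphisms is $\mathbb{F}_p$.
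\end{lem}
\begin{proof}
The difference map contracts the diagonal $\Delta$, is injective elsewhere, and is birational onto $C-C$. Suppose that $C-C$ is stable under translation by $c\in J(k)$, and apply lemma \ref{lemProd} to the resulting birational automorphism of $C\times C$. In the first case $h_1$ and $h_2$ act trivially on $J$, so $c=0$. In the second case $h_1$ acts as $-1$, so the divisors $y+h_1y$ form a pencil of degree two, which is excluded. Hence $\delta$ is generically injective. Its fibers are finite, except for $\delta^{-1}(0)$, which is the disjoint union of $\Delta$ and a finite set.

By duality, the completion of $R^i\delta_*\omega_{C\times C}$ at $0$ is the Matlis dual of $H^{2-i}_{\delta^{-1}(0)}(\cO)$, and $\kappa$ is dual to Frobenius. We have
$$H^j_\Delta(\cO)=\varinjlim_n H^{j-1}(\cO(n\Delta)/\cO).$$
The filtration by pole order on these sheaves has graded pieces $\omega^{-n}$ with $n\geq1$, and these have no sections. Hence $H^1_\Delta(\cO)=0$, which gives the vanishing. It also follows that $H^2_\Delta(\cO)$ has graded pieces $H^1(C,\omega^{-n})$.

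The Frobenius map $H^1(\omega^{-n})\to H^1(\omega^{-pn})$ is injective, because its kernel comes from $H^0(\mathcal{B}\otimes\omega_{C^{(p)}}^{-n})\subset H^0(\omega^{1-pn})=0$. So Frobenius multiplies pole orders by $p$. It does so as well on the local cohomology at a point. Therefore
\begin{equation}\label{eqNoFinite}
H^2_{\delta^{-1}(0)}(\cO)\text{ has no non-zero Frobenius-stable subspace of finite dimension.}
\end{equation}

Let $\cN\subset\cM$ be a Cartier submodule which is not nilpotent. Choose $e$ with $k(C\times C)^{p^e}\subset k(T)$. The sheaf $\cM$ is torsion free on $T$, and $h\kappa^e(\nu)=\kappa^e(h^{p^e}\nu)$. So the generic fiber of $\kappa^e\cN$ is a non-zero $k(C\times C)$-subspace of that of $\cM$, and hence is all of it. Thus locally $\cN\supset c\cM$ for some non-zero function $c$ on $T$.

On a smooth affine variety $U$ one has $\sum_e\kappa^e(c\,\omega_U)=\omega_U$ for every $c\neq0$. Indeed, at a closed point, $c$ does not lie in the ideal generated by the $p^e$-th powers of the parameters when $e$ is large. Since $\delta$ is finite away from $0$, the quotient $\cM/\cN$ is supported at $0$. It is zero by (\ref{eqNoFinite}).

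At the generic point of $T$, the trace maps $\cM$ onto $\omega_{k(T)}$. Its kernel is nilpotent, since $\kappa^e$ factors through it. So the crystal $\cM$ is non-zero there, it is simple, and its endomorphisms embed in those of the line $\omega_{k(T)}$. Multiplication by $h\in k(T)$ commutes with $\kappa$ only if $h^p=h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propMellin}]
By lemma \ref{lemSimple}, the Grothendieck dual of $\cM$ is $R\delta_*\cO[2]$. So $\cP:=\mathcal{H}^0\mathrm{FM}(\cM)$ is the second direct image on $Z$ of the family $L\boxtimes L^{-1}$, where $L=q(w)$, and its $V$-structure is induced by Frobenius. By the K\"unneth formula, its generic fiber tensored with $\KK_Z$ is $(\oE_Z,\Phi)$. By theorem \ref{teoBaudin}, $\cP$ is a simple $V$-crystal with endomorphism ring $\mathbb{F}_p$.

A subspace of $\oE_Z$, or a linear map between two such modules, is defined at a finite level of the tower $\tZ$. After multiplying $q$ and $q'$ by the same power of $p$, we may assume that it is defined over $k(Z)$.

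A non-zero proper $\Phi$-stable subspace then defines a $V$-submodule of $\cP$. The structure maps of this submodule and of the quotient are generically bijective, so neither is nilpotent. This is impossible, and so $\oE_Z$ is simple.

In (2), the curve $C'$ is not hyperelliptic. Otherwise its involution would identify $H^1(L^{-1})$ with $H^1(L)$, compatibly with Frobenius. As $g-1\geq2$, the symmetric tensors would be a non-zero proper submodule of $\oE'_Z$. So $\cP'$ is simple too.

Identify the generic fibers of $\cP$ and $\cP'$ by the given isomorphism. The intersection of the images of $\cP$ and $\cP'$ in this common space is a $V$-module of full rank. By simplicity it is isomorphic, as a crystal, to both. Thus the given isomorphism comes from an isomorphism of crystals $\cP\simeq\cP'$. Taking $(C',q')=(C,q)$ completes the proof of (1).

In general we get an isomorphism of crystals $\cM\simeq\cM'$, and hence $T=T'$. For large $e$ there is therefore a purely inseparable dominant rational map $h:C\times C\dashrightarrow(C'\times C')^{(p^e)}$ with $\delta'^{(p^e)}\circ h=F^e\circ\delta$. Here $F^e$ denotes the relative Frobenius. Lemma \ref{lemProd} gives a purely inseparable $h_1:C\to C'^{(p^e)}$ with
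$$\hat q'^{(p^e)}\circ h_{1*}=\pm F^e\circ\hat q.$$
If $\deg h_1\geq p^e$, write $h_1=F^e\circ\varphi$. Then $\hat q'\circ\varphi_*=\pm\hat q$, and we dualize. Otherwise write $F^e=h_1\circ\varphi$ with $\varphi:C'\to C$. Then $\hat q\circ\varphi_*=\pm\hat q'$.
\end{proof}

\subsection{Serre--Tate parameters in a family}\label{sez:ST}

Let $A$ be a perfect $k$-algebra and $z\in\tJ(A)$. On a divided power thickening killed by $p^m$, the $p^m$-th power of a local lifting of $L_{p^{-m}z}$ is canonically independent of the lifting. These powers define a crystal $\cL_z$ of rank one on $C_A/W(A)$ which lifts $L_z$. Its pull back by the absolute Frobenius is $\cL_{pz}$.

Assume that $L_z$ is non-trivial on each fiber, and set
$$H(z):=H^1_{\rm crys}(C_A/W(A),\cL_z).$$
We compute it by the de Rham complex of an auxiliary lifting $X^\circ$ of $C$ to $W$. The groups $H^0(L_z)$ and $H^1(L_z\otimes\omega)$ vanish on all fibers. So $H(z)$ is projective of rank $2g-2$ and commutes with change of $A$. It has the direct summand $\cF^\circ(z):=H^0(X^\circ_{W(A)},\cL_z\otimes\omega)$, and the quotient reduces modulo $p$ to $H^1(L_z)$. We use two standard properties, in which $F$ is defined when $L_{pz}$ is also non-trivial on each fiber.
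\begin{itemize}
\item[(a)] The $\sigma$-linear map $F:H(z)\to H(pz)$ sends $\cF^\circ(z)$ into $pH(pz)$. It induces the Frobenius map $H^1(L_z)\to H^1(L_{pz})$.
\item[(b)] Cup product is a perfect pairing $H(z)\times H(-z)\to W(A)$, for which $\cF^\circ(z)$ is the annihilator of $\cF^\circ(-z)$. It satisfies $\langle Fv,Fw\rangle=p\,\sigma\langle v,w\rangle$.
\end{itemize}
We now construct three subspaces. All of them commute with change of $A$.

\medskip
\textit{The unit root subspace.} Suppose that $z$ has good past. At a good point, (a) shows that $F$ takes complements of $\cF^\circ$ to complements of $\cF^\circ$. It also takes two complements which agree modulo $p^m$ to two which agree modulo $p^{m+1}$. So the images under $F^N$ of arbitrary complements in $H(p^{-N}z)$ converge to a complement $H_0(z)$ of $\cF^\circ(z)$. The map $F:H_0(p^{-1}z)\to H_0(z)$ is bijective. By (b), $H_0(z)$ is the annihilator of $H_0(-z)$. We set
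$$E(z):=\mathrm{Hom}\big(H(z)/H_0(z),H_0(z)\big)=H_0(z)\otimes H_0(-z).$$
Modulo $p$ this is $H^1(L_z)\otimes H^1(L_z^{-1})$. The complements of $H_0(z)$ form a torsor under $E(z)$, and we write $Q-Q'$ for the difference of two of them.

Suppose moreover that $z$ is good. By (b), the map induced by $F$ on $H/H_0$ is $p$ times a bijection, and the bijection $F\otimes F:E(z)\to E(pz)$ is $e\mapsto pFeF^{-1}$. If $Q$ is a complement of $H_0(pz)$, then $F^{-1}Q$ is a complement of $H_0(z)$. It is congruent to $\cF^\circ(z)$ modulo $p$ by (a), and
\begin{equation}\label{eqContract}
F^{-1}Q-F^{-1}Q'=p\,(F\otimes F)^{-1}(Q-Q').
\end{equation}

\medskip
\textit{The subspace of slope one.} If $z$ is ordinary, (\ref{eqContract}) shows that the subspaces $F^{-N}\cF^\circ(p^Nz)$ converge to a complement $H_1(z)$ of $H_0(z)$. We have
\begin{equation}\label{eqH1}
H_1(z)\equiv\cF^\circ(z)\pmod p,\qquad FH_1(z)=pH_1(pz).
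\end{equation}
In this case $H_0(z)=\bigcap_NF^NH(p^{-N}z)$, and $H_1(z)$ consists of those $v$ for which $p^N$ divides $F^Nv$ for all $N$. So maps which commute with $F$ respect both subspaces.

\medskip
\textit{The Hodge subspace of a lifting.} Let $X$ be a lifting of $C$ to $R$, and suppose only that $z$ has good past. Fix $r$ with $\fm^{p^r}\subset pR$ and put $A_R:=W(A)\otimes_WR$. The $r$-th power of the absolute Frobenius of $X_{A_R/p}$ factors through $C_A$. The resulting morphism lies over $\sigma^r\otimes1:W(A)\to A_R$. It pulls $\cL_{p^{-r}z}$ back to a line bundle with connection $\cL$ on the $p$-adic completion of $X_{A_R}$, and $\cL$ lifts $L_z$. We obtain an $A_R$-linear map
$$\rho:\ \sigma^{r*}H(p^{-r}z)\otimes_WR\longrightarrow H^1_{\rm dR}(X_{A_R},\cL)\longrightarrow H^1(X_{A_R},\cL).$$
Modulo $\fm$ it is $F^r$ followed by the projection onto $H^1(L_z)$. By Nakayama's lemma, its restriction to $\sigma^{r*}H_0(p^{-r}z)\otimes R$ is an isomorphism. Therefore
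$$\cF(z):=F^r(\ker\rho)[1/p]$$
is a complement of $H_0(z)\otimes_WK$ in $H(z)\otimes_WK$. By (\ref{eqContract}), the difference $\cF(z)-\cF^\circ(z)$ lies in $p^{-r}E(z)\otimes_WR$.

\begin{defi}
For $z$ ordinary we set $\lambda(z):=\cF(z)-H_1(z)\in p^{-r}E(z)\otimes_WR$. Given a surjection $Z\to J$, we write $E_Z$ and $\lambda$ for the values of $E(\cdot)$ and $\lambda(\cdot)$ over $A=\KK_Z$.
\end{defi}

Formula (\ref{eqPhi}) makes $E_Z$ a $\Phi$-module over the discrete valuation ring $W(\KK_Z)$, and $E_Z/p=\oE_Z$.

Let $t\in J[\ell^n](k)$ be ordinary, and let $\mathcal{G}$ be the $p$-divisible group of the Jacobian of $X_{\ell^n}$. The crystal $\cL_t$ is the one attached to the Teichm\"uller lifting of the character of the covering group defined by $t$. So $H(t)$ is an eigenspace of that group in $H^1_{\rm crys}(C_{\ell^n}/W)$. The Dieudonn\'e crystal of $\mathcal{G}$, with its Hodge filtration, is the first crystalline cohomology of the Jacobian (\cite{BBM}, \S2.5 and \S3.3). Hence $\rho$ is an eigencomponent of the map
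\begin{equation}\label{eqRho}
\sigma^{r*}\mathbb{D}(\mathcal{G}_k)\otimes_WR\longrightarrow\mathbb{D}(\mathcal{G})(R)\longrightarrow\mathrm{Lie}(\mathcal{G}^\vee)
\end{equation}
induced by the $r$-th Frobenius of $\mathcal{G}_{R/p}$. This map is functorial in $\mathcal{G}$. Up to sign, $\lambda(t)$ is a component of the logarithm of the Serre--Tate parameter, but we shall only use its functoriality.

\subsection{The pole along the theta divisor}

\begin{prop}\label{propPole}
Let $\zeta$ be as in lemma \ref{lemPast}, let $A$ be the local ring of $\tJ$ at $\zeta$, and let $z\in\tJ(A)$ be the tautological point. Then $\lambda\in E_J\otimes_WK$ does not belong to $E(z)\otimes_WK$. In particular $\lambda\neq0$.
\end{prop}
\begin{proof}
The point $z$ has good past, so $H_0(z)$ and $\cF(z)$ are defined. Suppose that $\lambda\in E(z)\otimes K$. Then the element $H_1-\cF^\circ$ of $E_J$ also lies in $E(z)\otimes K$. As $A$ is perfect, we have $W(\KK_J)\cap(W(A)\otimes_WK)=W(A)$. So $H_1$ extends to a complement of $H_0(z)$ over $W(A)$.

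By (\ref{eqH1}) at the generic point, this complement is congruent to $\cF^\circ(z)$ modulo $p$. For the same reason, if $v$ belongs to it, then $Fv/p$ lies in $H(pz)$ and its reduction modulo $p$ lies in that of $\cF^\circ(pz)$. By (b),
$$\langle Fv/p,Fw\rangle=\sigma\langle v,w\rangle\qquad\text{for all }w\in H(-z).$$

Reduce to the residue field of $A$, where $L_\zeta^{-1}\in\Theta$. We can choose $w$ whose image in $H^1(L_\zeta^{-1})$ is non-zero and is killed by Frobenius. Then $Fw$ reduces into $\cF^\circ(-pz)$, so the left side reduces to zero for all $v$. But the reductions of the elements $v$ fill $H^0(L_\zeta\otimes\omega)$, which is the dual of $H^1(L_\zeta^{-1})$. This is a contradiction.
\end{proof}

\section{The solvable fundamental group scheme}

\subsection{A Torelli theorem for $p$-divisible groups}

Let $X$ be a curve over $R$ with closed fiber $C$. The cover $X_{\ell^n}\to X$ is Galois with constant group $\Gamma_n:=T_\ell J/\ell^n$. Up to isomorphism it does not depend on the base point. We denote by $\mathcal{G}_n$ the $p$-divisible group of its Jacobian.

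\begin{teo}\label{teoTorelli}
Let $X$ and $X'$ be curves over $R$, and assume that $C$ is non-hyperelliptic of positive $p$-rank. Let $\beta:T_\ell J\to T_\ell J'$ be an isomorphism of $\ZZ_\ell$-modules. Suppose that for every $n$ there is an isomorphism $\mathcal{G}_n\simeq\mathcal{G}'_n$ over $R$ which is equivariant for $\beta:\Gamma_n\to\Gamma'_n$. Then $\beta$ is induced by a unique $R$-isomorphism $X\to X'$.
\end{teo}

No compatibility is required between different values of $n$, or with polarizations.

\begin{proof}
Only existence needs a proof. Note that the two genera are equal.

\medskip
\textit{Step 1: the data at torsion points.} We have $J[\ell^n](k)=\mathrm{Hom}(\Gamma_n,k^\times)$, so $\beta$ gives a group isomorphism $t\mapsto t'$ from $J[\ell^\infty](k)$ to $J'[\ell^\infty](k)$. Let $Z\subset J\times J'$ be the Zariski closure of its graph $\Lambda$. As $\Lambda$ is divisible, $Z$ is an abelian subvariety. The projections $q:Z\to J$ and $q':Z\to J'$ are surjective.

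Let $\Sigma\subset\Lambda$ be the set of pairs for which $t$ and $t'$ are both ordinary. We denote such a pair simply by $t$. By lemma \ref{lemCount}, $\Sigma$ has density one in $\Lambda=\bigcup\Lambda[\ell^n]$.

The set $\Sigma$ is Zariski dense in $Z$. Indeed, suppose that a proper closed subset contains it. The intersection of all $\Lambda$-translates of this subset is stable under $Z$, hence empty. So finitely many translates have empty intersection, which contradicts density one. Since $p\Sigma=\Sigma$, the set $\Sigma$ is dense in $\tZ$ too. By ``almost all $t$'' we mean all $t\in\Sigma$ in some non-empty open subset of $\tZ$.

For $t\in\Sigma$ of order $\ell^n$, the isomorphism $\mathcal{G}_n\simeq\mathcal{G}'_n$ gives an isomorphism $u_t:H(t)\to H'(t')$. These maps commute with $F$, so they respect $H_0$ and $H_1$. By (\ref{eqRho}) they also respect $\cF$. The induced isomorphisms $v_t:E(t)\to E'(t')$ therefore commute with $F\otimes F$, and $v_t(\lambda(t))=\lambda'(t')$.

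Fix a basis $(b_j)$ of $R$ over $W$, and write $p^r\lambda=\sum\lambda_j\otimes b_j$ with $\lambda_j\in E_Z$. Do the same for $\lambda'$. The tautological point over the local ring of $\tZ$ at $t\in\Sigma$ is ordinary for both curves. So each $\Phi^i\lambda_j$ and $\Phi^i\lambda'_j$ has a value at $t$, and
\begin{equation}\label{eqMatch}
v_t\big((\Phi^i\lambda_j)(t)\big)=(\Phi^i\lambda'_j)(t)\qquad(i\in\ZZ,\ t\in\Sigma).
\end{equation}

An arbitrary $e\in E_Z$ has, for each $N$, a value $e(t)\in E(t)/p^N$ for almost all $t$. To see this, note that the modules $H/p^N$ form a locally free $W_N(\cO)$-module on an open subset of $\tZ$, and that $E$ is a direct summand of $\mathrm{End}(H)$ over the local ring at each $t\in\Sigma$. By density, these values vanish for almost all $t$ if and only if $e\in p^NE_Z$.

\medskip
\textit{Step 2: the maps $v_t$ are algebraic.} By proposition \ref{propMellin}, $E_Z/p$ is simple, and hence so is $E_Z[1/p]$. By proposition \ref{propPole}, some $\lambda_j$ is not zero. So we can choose a basis $e_1,\dots,e_d$ of $E_Z[1/p]$ among the elements $\Phi^i\lambda_j$. Let $e'_1,\dots,e'_d$ be the corresponding elements $\Phi^i\lambda'_j$. Define a linear map $\gamma:E_Z[1/p]\to E'_Z[1/p]$ by $\gamma(e_i)=e'_i$.

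For $e\in E_Z$, write $p^me=\sum a_ie_i$ with $a_i\in W(\KK_Z)$. By (\ref{eqMatch}), for almost all $t$ the value of $\sum a_ie'_i$ is $p^mv_t(e(t))$ modulo $p^{N+m}$. Hence $\gamma(e)\in E'_Z$, and for each $N$
\begin{equation}\label{eqGamma}
(\gamma e)(t)\equiv v_t(e(t))\pmod{p^N}\quad\text{for almost all }t.
\end{equation}
By density, $\gamma$ inherits the properties of the $v_t$. It is an isomorphism $E_Z\to E'_Z$, it commutes with $\Phi$, and $\gamma(\lambda)=\lambda'$.

\medskip
\textit{Step 3: the closed fibers, up to a twist.} Apply proposition \ref{propMellin} to $\gamma$ modulo $p$. After possibly exchanging the curves, we get a purely inseparable $\varphi:C\to C'$, of degree $p^\nu$ say, with $q=\varepsilon\,\varphi^*\circ q'$ and $\varepsilon=\pm1$. The exchange is harmless, because both closed fibers are now known to be non-hyperelliptic of positive p-rank. The projections identify $\tZ$ with $\tJ$ and with $\tJ'$, and corresponding points satisfy $z=\varepsilon\,\varphi^*z'$.

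We may view $\varphi$ as the $\nu$-th relative Frobenius. Then $z'$ is the $\sigma^\nu$-twist of $\varepsilon p^{-\nu}z$, and $\varphi^*:H'(z')\to H(\varepsilon z)$ is the linearization of $F^\nu$. This map commutes with $F$ and multiplies the pairing by $p^\nu$. If $z$ has good past, then so does $z'$, and $\varphi^*$ is an isomorphism on the unit root subspaces. In that case we obtain an isomorphism
$$\psi:=\varphi^*\otimes\varphi^*:\ E'(z')\longrightarrow E(\varepsilon z)=E(z),$$
where the last identification exchanges the two factors if $\varepsilon=-1$.

At the generic point, $\psi\circ\gamma$ is an automorphism of the $\Phi$-module $E_Z$. Since $\mathrm{End}(E_Z/p)=\mathbb{F}_p$, successive approximation gives $\mathrm{End}(E_Z)=\ZZ_p$. Thus
$$\psi\circ\gamma=c\in\ZZ_p^\times,\qquad\psi(\lambda')=c\lambda.$$

By (\ref{eqGamma}), $\psi\circ v_t$ is a scalar modulo $p$ for almost all $t$. The map $v_t$ is a tensor product of isomorphisms between corresponding factors. If $\varepsilon=-1$, then $\psi\circ v_t$ modulo $p$ would take a subspace $H^1(L_t)\otimes w$, with $w\neq0$, to a subspace $w'\otimes H^1(L_t^{-1})$. A scalar cannot do this, as $g-1\geq2$. So $\varepsilon=1$.

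\medskip
\textit{Step 4: $\nu=0$ and $c=1$.} In terms of homomorphisms from $H'/H'_0$ to $H'_0$ we have $\psi(e)=p^\nu\varphi^*\circ e\circ(\varphi^*)^{-1}$. At the generic point $\varphi^*H'_1[1/p]=H_1[1/p]$. Therefore
$$\cF-\varphi^*\cF'=\lambda-p^{-\nu}\psi(\lambda')=(1-p^{-\nu}c)\,\lambda.$$
The left side is defined at every point with good past. In particular it lies in the module $E(z)\otimes_WK$ of proposition \ref{propPole}. That proposition forces $c=p^\nu$. Since $c$ is a unit, $\nu=0$ and $c=1$.

From now on we identify $C'$ with $C$ through $\varphi$. Then $\beta$ and $\gamma$ are identity maps, and $\lambda'=\lambda$.

\medskip
\textit{Step 5: the liftings.} For almost all $t$, the values $e_i(t)=e'_i(t)$ form a basis of $E(t)[1/p]$. So $v_t=1$ by (\ref{eqMatch}). The map $u_t$ preserves $H_0(t)\oplus H_1(t)$ and acts trivially on $\mathrm{Hom}(H_1(t),H_0(t))$. It is therefore a scalar $w_t\in W^\times$, and $u_{p^it}=\sigma^i(w_t)$ for all $i$.

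Let $\ell^n$ be the order of $t$. The orbit $\{p^it\}$ determines a direct factor of the ring $\ZZ_p[\Gamma_n]$, and hence direct factors $\mathcal{G}_t$ of $\mathcal{G}_n$ and $\mathcal{G}'_t$ of $\mathcal{G}'_n$. They have the same closed fiber. The scalars $\sigma^i(w_t)$ are the eigenvalues of a unit of this factor of $\ZZ_p[\Gamma_n]$. Correcting the given isomorphism by that unit, we obtain an isomorphism $\mathcal{G}_t\simeq\mathcal{G}'_t$ which is the identity on the closed fiber.

Suppose that $X$ and $X'$ have been identified, as deformations of $C$, over $R/\fm^m$ for some $m\geq1$. Their difference over $R/\fm^{m+1}$ is a class
$$\xi\in H^1(C,\omega^{-1})\otimes\fm^m/\fm^{m+1}.$$
In the deformation theory of Grothendieck and Messing (\cite{Mes}, Chapter V), the difference between $\mathcal{G}_n$ and $\mathcal{G}'_n$ over $R/\fm^{m+1}$ is the difference of their Hodge filtrations. This is the cup product with $\xi$, from $H^0(C_{\ell^n},\omega)$ to $H^1(C_{\ell^n},\cO)$. A homomorphism of $p$-divisible groups over $R/\fm^m$ is determined by its closed fiber. So the isomorphism $\mathcal{G}_t\simeq\mathcal{G}'_t$ lifts the identification over $R/\fm^m$. It follows that cup product with $\xi$ vanishes on $H^0(L_t\otimes\omega)$ for almost all $t$.

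By density, and since these spaces form a vector bundle on $J\setminus\{0\}$, the same holds for every $L\not\simeq\cO_C$. By Serre duality, $\xi$ annihilates the images of all the product maps
$$H^0(L\otimes\omega)\otimes H^0(L^{-1}\otimes\omega)\longrightarrow H^0(\omega^2),\qquad L\not\simeq\cO_C.$$
The divisor of a general section of $\omega^2$ has at least two points in its support. Write it as $D_1+D_2$, with each $D_i$ effective of degree $2g-2$. After exchanging two distinct points if necessary, $D_1$ is not canonical. So the section is one of these products. Hence $\xi=0$.

By induction, $X$ and $X'$ are isomorphic as formal deformations of $C$. The isomorphism is algebraic by Grothendieck's existence theorem, and it induces $\beta$.
\end{proof}

\subsection{Families over a Dedekind scheme}

\begin{lem}\label{lemCover}
For every curve $C$ over $k$ and all large $e$, the curve $C_{\ell^e}$ is non-hyperelliptic and has positive $p$-rank.
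\end{lem}
\begin{proof}
The group $(\ZZ/\ell^e)^{2g}$ acts freely on $C_{\ell^e}$. A hyperelliptic involution is central and has a fixed point, so this group would embed in $PGL_2(k)$. That is impossible, since finite abelian subgroups of $PGL_2(k)$ of order prime to $p$ are generated by two elements.

For large $e$, lemma \ref{lemCount} gives an ordinary $t\in J[\ell^e](k)$. Frobenius is bijective on the non-zero subspace $\sum_iH^1(L_{p^it})$ of $H^1(C_{\ell^e},\cO)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoMain}]
Choose a local injection $\cO_{S,s}\to R$ into a complete discrete valuation ring with algebraically closed residue field, and an embedding of $k(\bar\eta)$ in $\overline K$ over it. In case (2) take $e=0$. In case (1) take $e$ as in lemma \ref{lemCover} for the closed fiber of $X_R$. Put $Y=X_{\ell^e}$ and $U=\Pi[\ell^e]$, and define $Y'$ and $U'$ in the same way.

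By lemma \ref{lemTorsor} and the remarks after it, $\alpha$ induces compatible Galois-equivariant isomorphisms
$$\Pi/U[\ell^n][p^m]\simeq\Pi'/U'[\ell^n][p^m].$$
These give an isomorphism $\beta$ from $U^{ab}\otimes\ZZ_\ell=T_\ell J_Y$ to $T_\ell J_{Y'}$. They also give isomorphisms
$$U[\ell^n]^{ab}\otimes\ZZ_p\simeq U'[\ell^n]^{ab}\otimes\ZZ_p,$$
equivariant for $\mathrm{Gal}(\overline K/K)$ and for conjugation by $U/U[\ell^n]$. The two sides are the $p$-adic Tate modules of the Jacobians of $Y_{\ell^n}$ and $Y'_{\ell^n}$. The Tate module functor is fully faithful on $p$-divisible groups over $R$ (\cite{Tate}, Theorem 4). So theorem \ref{teoTorelli} applies, and $\beta$ is induced by an isomorphism $f_Y:Y_R\to Y'_R$.

For $\theta\in\Pi/U$, the automorphisms $f_Y\theta f_Y^{-1}$ and $\alpha(\theta)$ of $Y'_R$ agree on $T_\ell J_{Y'}$, so they are equal. Thus $f_Y$ descends to an isomorphism $f:X_R\to X'_R$. It agrees with $\alpha$ on $T_\ell J_X$, because $T_\ell J_Y\to T_\ell J_X$ has open image. This property characterizes $f$.

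The scheme $\mathbf{Isom}_S(X,X')$ is finite and unramified over $S$ (\cite{DM}, Theorem 1.11). So $f$ is defined over $\bar\eta$. Since $\alpha$ is Galois-equivariant, uniqueness shows that $f$ is defined over $\eta$. It extends to $S$ because $S$ is normal and $\mathbf{Isom}_S(X,X')$ is finite.
\end{proof}

\begin{cor}\label{corProl}
Let $\alpha:\pi_1(X,x)\to\pi_1(X',x')$ be an isomorphism, and let $f$ be given by Theorem \ref{teoMain}. Then $\alpha$ and $f$ induce the same outer isomorphism between the maximal pro-$\ell$ quotients of $\Pi$ and $\Pi'$.
\end{cor}
\begin{proof}
By lemma \ref{lemTorsor}, the preceding proof applies to each of the subgroups $U=\Pi[\ell^e][\ell]\cdots[\ell]$. It gives an $\alpha$-equivariant isomorphism of the corresponding covers, which lies over $f$ by uniqueness. So $\alpha$ and $f$ agree on $\Pi/U$ up to an inner automorphism. The limit of the groups $\Pi/U$ is the pro-$\ell$ quotient, and we conclude by compactness.
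\end{proof}

\subsection{Examples}\label{sez:Ex}

\indent\textit{1. Admissible bases.} Theorem \ref{teoMain} applies to every discrete valuation ring of mixed characteristic, with arbitrary residue field and ramification, including $p=2$. It also applies to every non-empty open subscheme of the spectrum of a ring of integers on which some prime is invertible. Our argument does not treat bases on which no prime is invertible.

\medskip
\textit{2. The abelian quotient is not enough.} Let $C$ be an ordinary non-hyperelliptic curve of genus three over $k$. Since $\mathrm{Sym}^2H^0(\omega)\simeq H^0(\omega^2)$, deforming $C$ is the same as deforming its polarized Jacobian. So the canonical lifting of $J$ is the Jacobian of a curve $X$ over $W$. By \cite{Ant},
$$\pi_1(X,x)^{(1)}\simeq\ZZ_p^3\times\ZZ_p(1)^3\times\prod_{\ell\neq p}\ZZ_\ell^6,$$
whatever $C$ is. These curves depend on six moduli, and they satisfy the hypothesis of Theorem \ref{teoMain} (2). So the number of steps in that statement is the least possible.

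\medskip
\textit{3. A point of positive characteristic is needed.} Over $\mathbb{C}[[t]]$ every finite and flat group scheme is constant. There $\pi_1(X,x)$ is the constant profinite surface group, and it depends only on the genus.

\end{document}
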